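\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\ST}{\textsc{Steiner Tree}}
\title{A Complexity Dichotomy for Steiner Tree\\ on Minor-Closed Classes of Instances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the minor-closed classes of instances on which Steiner Tree with polynomially bounded weights can be solved in polynomial time. Here minors are formed by deletions and contractions only, so a terminal never becomes a non-terminal. We give three families of obstructions. A class that contains none of these families admits a randomized polynomial time algorithm, and on every other class the problem is W[1]-hard. The algorithm covers minimum spanning trees, the instances that reduce to matroid parity, and all instances whose terminals avoid a rooted planar minor. The last case was conjectured by Protopapas, Thilikos and Wiederrecht.
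\end{abstract}

\section{Introduction}
In \ST{} we are given an $n$-vertex graph $G$, non-negative integer edge weights $w$ with sum $W$, and a set $T$ of \emph{terminals}. We seek a connected subgraph of minimum weight that contains $T$. The other vertices are called \emph{Steiner vertices}. The problem is NP-hard even on planar graphs~\cite{GJ}, but it is tractable in several situations:
\begin{enumerate}
\item Every vertex is a terminal. This is the minimum spanning tree problem.
\item The number of terminals is bounded~\cite{DW}, or the treewidth is bounded. See~\cite{JS} for a common generalization.
\item The graph is planar and a bounded number of faces cover the terminals~\cite{EMV}.
\item Every component of $G-T$ has at most three neighbours. This is a matroid parity problem~\cite{CGM,PS,IK}.
\end{enumerate}
The algorithms for these cases have little in common. It is natural to ask whether one structural condition explains them all, and whether anything tractable lies beyond it.

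\paragraph*{Rooted Minors.}
Groenland, Nederlof and Koana~\cite{GNK} extended the one-face case to instances with no $K_4$-minor whose branch sets all contain terminals, and asked which other excluded minors give tractability. Protopapas, Thilikos and Wiederrecht~\cite{PTW} conjectured that a class closed under rooted minors is tractable exactly if it excludes a grid with a terminal in every branch set (see also~\cite{GPW}). An analogous statement was recently proved for \textsc{Terminal Cyclability}~\cite{BCW}.

Rooted minors allow us to forget that a vertex is a terminal. For this reason they cannot account for cases 1 and 4: every instance is a rooted minor of a spanning tree instance. Weights can simulate the deletion or the contraction of an edge, but they cannot simulate forgetting a terminal. We therefore use a finer relation. A \emph{minor} of $(G,T)$ is obtained by deleting vertices and edges and by contracting edges, where a contracted edge becomes a terminal if and only if one of its ends was a terminal. Weights are not restricted by membership in a class. Each of the four cases above is contained in a proper minor-closed class.

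\paragraph*{Our Result.}
For $p\in\{2,3\}$ and $r\in\{3,4\}$, the instance $O^{p,r}_k$ consists of the following.
\begin{itemize}
\item An $rk\times rk$ grid of terminals and, unless $(p,r)=(3,4)$, one more terminal $x$.
\item For all $i,j<rk$, a Steiner vertex called a \emph{claw}. It is adjacent to $(i,j)$ and $(i+1,j)$, and to $(i,j+1)$ if $p=3$ or to $x$ if $p=2$.
\item For each of the $k$ consecutive intervals of $r$ vertices of the first row, a Steiner vertex called a \emph{star}. It is adjacent to this interval, and also to $x$ if $r=3$.
\end{itemize}
Thus there are Steiner vertices of degree three all over the grid, and Steiner vertices of degree four along one side.

\begin{theorem}\label{thm:main}
Let $\mathcal C$ be a minor-closed class of instances.
\begin{enumerate}
\item If for some $k$ the class $\mathcal C$ contains none of $O^{3,4}_k$, $O^{3,3}_k$, $O^{2,3}_k$, then \ST{} on $\mathcal C$ can be solved by a randomized algorithm in time polynomial in $n$ and $W$.
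\item Otherwise \ST{} on $\mathcal C$ is W[1]-hard, in the following sense. Deciding whether an $N$-vertex graph has an $\ell$-clique reduces to it in time $f(\ell)N^{O(1)}$, with $W\le f(\ell)N^{O(1)}$.
\end{enumerate}
\end{theorem}

By rounding weights, the first case gives a randomized FPTAS for arbitrary weights. In the second case an FPTAS, like a polynomial time algorithm, would make \textsc{Clique} fixed-parameter tractable by a randomized algorithm.

The first case includes 1--4 above. It also includes classes such as the planar instances whose \emph{Steiner} vertices lie on a bounded number of faces. For instances without a large grid of terminals as a minor, our algorithm is deterministic and allows arbitrary weights (Lemma~\ref{lem:dp}). Together with~\cite{GJ}, this proves the conjecture from~\cite{PTW}.

The exponent of our algorithm depends on $\mathcal C$ and is very large. We leave open whether randomization and the dependence on $W$ can be avoided in general, and whether the second case is always NP-hard.

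\paragraph*{Our Approach.}
As in~\cite{GNK}, we first use virtual edges to make the graph essentially $3$-connected. We also delete the heaviest edge of every cycle of terminals. After this, every large grid of terminals comes with claws all over it, so only few stars can be attached to it. We deduce that, as seen from the grid, the instance falls apart along terminals into pieces with at most three attachments, up to a bounded set of apex vertices. Such pieces can be combined with Pfaffians.

Where there is no grid of terminals, we order the terminals so that every solution has bounded treewidth together with the path through this order. The order plays the role of the face in~\cite{EMV} and of the cycle in~\cite{GNK}. The two methods call each other along an unbreakable tree decomposition.

For hardness, $O^{2,3}_k$ offers planar matching together with other gadgets on the outer face only, and we have no gadget that lets two wires cross. We instead send all signals through one electrical network and separate them by linear algebra.

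\section{Preliminaries}
A \emph{model} of a minor consists of disjoint connected \emph{branch sets}, where a branch set contains a terminal if and only if it represents a terminal. We write $N(I)$ for the set of neighbours of $I$ outside $I$, and $N[I]=I\cup N(I)$. An instance is \emph{$k$-free} if none of the four instances $O^{p,r}_k$ is a minor of it.

An instance has \emph{type $(p,r)$} if the following holds. Its Steiner vertices are pairwise non-adjacent, and each is declared a claw or a star. There is a terminal $x$ with only Steiner neighbours (absent for type $(3,4)$) such that $G-x$ is drawn in a disc with the stars on the boundary. A claw has at most $p$ neighbours in $G-x$, and is adjacent to $x$ only if $p=2$. A star has at most $r$ neighbours in $G-x$, and is adjacent to $x$ only if $r=3$.

\begin{observation}\label{obs:type}
Every instance of type $(p,r)$ is a minor of $O_k^{p,r}$ for all large $k$.
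\end{observation}
\begin{proof}
Deform the drawing so that its claws and stars lie on distant claws and stars of $O^{p,r}_k$, with their edges leaving along the edges of those vertices. Delete the other Steiner vertices. Each terminal of $G-x$, together with its share of the incident edges, is a tree in the drawing. These trees are disjoint, and a fine grid approximates them by disjoint connected sets.
\end{proof}

An instance of type $(2,3)$ is a minor of one of type $(2,4)$: subdivide each edge between a star and $x$ by a terminal and a claw. Hence a class as in Theorem~\ref{thm:main}(1) is $k$-free for some $k$. A class as in Theorem~\ref{thm:main}(2) contains all instances of one of the types $(3,4)$, $(3,3)$, $(2,3)$.

\paragraph*{Cutting off.}
A \emph{terminal grid} of order $g$ is a model of the $g\times g$ grid all of whose vertices are terminals. Fix one. We call a number \emph{bounded} if it is bounded in terms of $k$, independently of $g$. We always take $g$ much larger than the bounded numbers involved.

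For a set $Z$ of bounded size, all rows and columns that miss $Z$ lie in one component of $G-Z$, the \emph{big} one. We say that $Z$ \emph{cuts off} $Y$ if $Y$ misses the big component. A connected set $I$ is \emph{small} if $N(I)$ has bounded size and cuts off $I$.

The \emph{rank of $Y$ in $G-C$} is the least size of a set $Z$ such that $C\cup Z$ cuts off $Y$, truncated at a large value. This is the rank function of a matroid~\cite[Section~12]{RS10}, whose independent sets are called \emph{free}.

\begin{lemma}\label{lem:imp}
Given a set $Y$, a bounded $p$ and a set $C$ of bounded size, one can compute a set $A\supseteq C$ of bounded size with the following property. Suppose $|Z|\le p$ and $C\cup Z$ cuts off $Y$, and let $R$ be the union of the components of $G-C-Z$ that meet $Y$. Then $A$ cuts off $Y\cup N[R]$.
\end{lemma}
\begin{proof}
One of the first $p+|C|+1$ rows misses $C\cup Z$. In $G-C$, add a source adjacent to $Y$ and contract this row to a sink. Then $Z$ separates source from sink. There is an important separator of size at most $p$ whose source side contains that of $Z$, and there are at most $4^p$ important separators of this size~\cite{Marx}. Let $A$ consist of $C$ and of these separators, taken over all the rows considered.
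\end{proof}

We use the following known results.
\begin{description}
\item[Flat walls~\cite{RS13,KTW}.] For every $t$ there is an $a$ such that every sufficiently large wall in a graph $G$ yields one of two outcomes. The first is a $K_t$-model each of whose branch sets meets $t$ horizontal or $t$ vertical paths of the wall. The second is a set $A$ of at most $a$ vertices and a subwall of prescribed order that is flat in $G-A$. We only use that, for the perimeter $P$ of any subwall in the interior of the flat wall, $A\cup P$ separates the wall vertices inside $P$ from those outside.
\item[Linking to a clique~\cite{RS13}.] Suppose $G$ has a $K_t$-model with $t\ge2|Z|$, and no separation $(U,U')$ of order less than $|Z|$ has $Z\subseteq U$ and a branch set disjoint from $U$. Then for every partition of $Z$ there are disjoint connected subgraphs containing its classes.
\item[Linking to a grid~\cite{MSW}.] Let $m\ge|Z|$. Suppose $G$ has a model of a sufficiently large grid, and no separation $(U,U')$ of order less than $|Z|$ has $Z\subseteq U$ and a whole row in $U'$. Then the model of some $m\times m$ subgrid can be extended, by enlarging only the first $|Z|$ branch sets of its first row, so that each of these contains a vertex of $Z$.
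\item[Unbreakable decompositions~\cite{CKL}.] For fixed $\kappa$, one can compute in polynomial time a tree decomposition of adhesion at most $\kappa$ with the following property. For every bag $X$ and every separation of $G$ of order at most $\kappa$, one side contains at most $(\kappa+1)^5$ vertices of $X$.
\end{description}

\section{Finding an obstruction or a decomposition along terminals}
We call an instance \emph{reduced} if
\begin{itemize}
\item $G$ is a subdivision of a simple $3$-connected graph, and all subdividing vertices are terminals, and
\item there is a vertex $v_0$ such that every cycle avoiding $v_0$ contains a Steiner vertex.
\end{itemize}
If we delete two vertices from such a graph, the remaining vertices of degree at least three stay connected to each other. All Steiner vertices have degree at least three.

A connected set $I$ is \emph{$A$-light} if it is disjoint from $A$ and has at most three neighbours once $A$ is identified to a single vertex. That is, $|N(I)|\le3$ or $|N(I)\setminus A|\le2$. This section proves the following lemma.

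\begin{lemma}\label{lem:struct}
For every $k$ there is an $a$ with the following property. Given a reduced $k$-free instance and a terminal grid of sufficiently large order, one can compute in polynomial time sets $A\subseteq M\subseteq A\cup T$ with $|A|\le a$ such that every component of $G-M$ is small and $A$-light.
\end{lemma}

The stars of an obstruction will come from the following structure. An \emph{$r$-system} of size $N$ consists of a set $C$ of bounded size, disjoint connected \emph{bodies} $D_1,\dots,D_N$, and disjoint sets $Z_i\subseteq N(D_i)$ of $r$ \emph{ports} each. The set $Z=\bigcup Z_i$ is free in $G-C$, and one of the following holds.
\begin{itemize}
\item $r=4$, the bodies consist of Steiner vertices, and $C$ is their union.
\item $r=3$, and each $D_i$ is small and disjoint from $C\cup Z$, with $N(D_i)\setminus C=Z_i$. Moreover, there is an $x\in C$ such that each $D_i$ contains a connected set $K_i$ of Steiner vertices with four paths through $D_i$ to the three ports and to $x$, disjoint outside $K_i$.
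\end{itemize}

\begin{lemma}\label{lem:extract}
There is a bounded $N$ such that a reduced $k$-free instance has no $3$-system and no $4$-system of size $N$.
\end{lemma}
\begin{proof}
Suppose there is an $r$-system with $N$ large in terms of $k$. Let $G_1$ be $G$ without $C$ and the bodies. A path in $G-C$ from $Z$ to a row that avoids the bodies meets no body after its last port. So $Z$ is free in $G_1$ as well.

Many consecutive rows miss $C\cup Z\cup\{v_0\}$, and hence the bodies. In them we take a large wall such that each branch vertex $v$ of the wall lies in its own branch set $B_v$ of the grid, and $B_v$ meets the wall in a connected set. We apply the flat wall theorem in $G_1$, with $t$ large in terms of $N$ and $k$.

\emph{Case 1: there is a clique model.} No set of bounded size cuts off $T$. We can thus extend $Z$ to a free set by adding one terminal for each terminal of $O^{3,r}_k$. A branch set of the clique that misses a separator of order less than $t$ lies in the big component, so we can link this free set to the clique.

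Assign a body to every claw, every star and every grid edge of $O^{3,r}_k$, and one more to $x$ if $r=3$. Group the ports with the new terminals according to the incidences of $O^{3,r}_k$, and connect each group. The bodies assigned to edges and to $x$ are absorbed into terminal branch sets. This is a model of $O^{3,r}_k$, a contradiction.

\emph{Case 2: there is a flat subwall.} Let $A$ consist of its apex set, $C$ and $Z$. Passing to a smaller subwall, we may assume that its sets $B_v$ avoid $A$.

\emph{Finding claws.} Place in the flat wall a large square array of pairwise distant subwalls of constant size, the \emph{cells}. In a cell with perimeter $P$, fix a brick $Q$ disjoint from $P$. Fix also three disjoint paths of the cell from $Q$ to vertices $p_1,p_2,p_3\in P$ at which wall edges leave the cell. Let $J$ be the union of $P$ and the component of $G-A-P$ that contains $Q$. By flatness, the sets $J$ of different cells are disjoint, and they avoid the rest of the wall and the sets $B_v$ away from the cells.

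The cycle $Q$ contains a Steiner vertex $s$. We claim that no set $Z'\not\ni s$ of two vertices separates $s$ from $\{p_1,p_2,p_3\}\cup A$ in $G[J\cup A]$.
\begin{itemize}
\item If $Z'\subseteq P$, then $Z'$ misses $Q$ and one of the three paths.
\item Otherwise $P-Z'$ is connected and contains some $p_i$. As the instance is reduced, $G-Z'$ has a path from $s$ to $P$. This path stays in $J$ until it first meets $P\cup A$.
\end{itemize}
The cell contains two paths from $s$ to $p_1$ and $p_2$ that share only $s$. One augmentation gives three such paths in $G[J\cup A]$, which end in $p_1$, in $p_2$, and in a vertex of $\{p_3\}\cup A$. Colour the cell by the third end, using one colour for all the vertices $p_3$.

For any prescribed $m$, some square subarray can be cut into $m\times m$ blocks that all contain a cell of the same colour. Indeed, if a block misses the first colour, we recurse into this block with one colour fewer. We keep one such cell from each of a sparse square array of blocks, and contract the wall around these cells as in Observation~\ref{obs:type}. The sets $B_v$ supply the terminals. We obtain a model of a large grid of terminals with all its claws. Here either $p=3$, or $p=2$ and all third paths end in one vertex $y\in A$.

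\emph{Attaching the bodies.} If $p=2$, deleting $y$ lowers the rank of $Z$ by at most one. After discarding at most two bodies with their ports, no body contains $y$ and $Z$ is free in $G_1-y$. Temporarily merge each claw, and the interior of its path to $y$, into an adjacent terminal branch set. Link $Z$ to the resulting grid model in $G_1-y$ (in $G_1$ if $p=3$), and undo the merging outside the first row. Now the ports lie in distinct branch sets of the first row.

Number the ports of body $i$ as $z_i^1,\dots,z_i^r$ from left to right. By Ramsey's theorem we may assume that all pairs of bodies $i<j$ interleave their ports in the same way. For each $\alpha<r$, either all the ports $z^\alpha_i$ precede all the ports $z^{\alpha+1}_j$, or the two sequences alternate. So $\{1,\dots,r\}$ splits into intervals, which we call groups, and different groups occupy disjoint intervals of the row. Within a group, the ports of each body are consecutive, and the bodies appear in increasing or decreasing order.

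We keep every $r$th body $i$ and use the bodies $i+1,\dots,i+r-1$ as its helpers. Give each port of $i$ outside the first group its own helper. Within each group, join these ports to ports of their helpers by nested paths in the first $r$ rows. Continue each path through the helper to the helper's first port. Now body $i$ has $r$ disjoint connections to the first group, and the connections of different kept bodies do not interleave. Extend them down to row $r+1$ and merge columns.

This gives a model of $O^{p,r}_{k+1}$, except that $x$ and $y$ may be distinct and need not be terminals. We merge them with each other, with the last $r$ columns, and with the claws and the star on these columns. The result contains $O^{p,r}_k$, a contradiction.
\end{proof}

The next lemma either packs many sets with free neighbours, or blocks all of them at once.

\begin{lemma}\label{lem:pack}
Let $\mathcal K$ be a family of connected sets of size at most two, let $r\in\{3,4\}$, and let $N$ and $|C|$ be bounded. One can compute one of the following.
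\begin{enumerate}
\item Disjoint $K_1,\dots,K_N\in\mathcal K$ avoiding $C$, and disjoint $r$-sets $Z_i\subseteq N(K_i)$ whose union is free in $G-C-\bigcup K_i$.
\item A set $A\supseteq C$ of bounded size such that every $K\in\mathcal K$ in the big component of $G-A$ is cut off by $A$ together with at most $r-1$ vertices outside $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a maximal family as in (1), and suppose it has fewer than $N$ members. Put $C'=C\cup\bigcup K_i$ and $Z=\bigcup Z_i$. Let $A$ be given by Lemma~\ref{lem:imp} for $Y=Z$, $C'$ and $p=|Z|+r+1$. Let $B$ be the big component of $G-A$, and let $K\in\mathcal K$ with $K\subseteq B$.

Suppose that $|Z'|\le|Z|+r-1$ and that $C'\cup K\cup Z'$ cuts off $Z$. Let $R$ be the union of the components of $G-C'-K-Z'$ that meet $Z$. The vertices of $K\cup Z'$ that lie in $Z\cup N(R)$ already cut off $Z$ in $G-C'$, so there are at least $|Z|$ of them. By Lemma~\ref{lem:imp} none of them lies in $B$. Hence
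\[ |Z'\setminus B|\ge|Z|\quad\text{and}\quad|Z'\cap B|\le r-1. \]
In particular $Z$ is free in $G-C'-K$.

If $Z\cup N(K)$ had rank at least $|Z|+r$ in $G-C'-K$, we could add $r$ neighbours of $K$ to $Z$ and enlarge the family. So there is a set $Z'$ as above, disjoint from $K$, for which $C'\cup K\cup Z'$ also cuts off $N(K)$. Then $A\cup(Z'\cap B)$ cuts off $K$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:struct}]
Let $\mathcal K$ consist of the single Steiner vertices and the pairs of adjacent Steiner vertices. Let $N$ be as in Lemma~\ref{lem:extract}.

\emph{Step 1: choosing apices.} Apply Lemma~\ref{lem:pack} to $\mathcal K$ with $r=4$ and $C=\emptyset$. The first outcome would be a $4$-system, so we get a set $A_0$. Let $\mathcal K'$ consist of the members of $\mathcal K$ that lie in the big component of $G-A_0$ but in no small $A_0$-light set. Apply Lemma~\ref{lem:pack} to $\mathcal K'$ with $r=3$, $C=A_0$ and $N(|A_0|+1)$ in place of $N$.

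Suppose the first outcome occurs. By the choice of $A_0$, each $K_i$ lies in a small set $D_i$ that avoids $A_0$ and for which $Y_i=N(D_i)\setminus A_0$ has at most three vertices. In $G-A_0$, whatever cuts off $Y=\bigcup Y_i$ also cuts off the free set $\bigcup Z_i$. Hence the $Y_i$ are disjoint triples and $Y$ is free. No vertex of $Y$ lies in a set $D_i$, since $Y_i$ would cut it off. So the $D_i$ are distinct components of $G-A_0-Y$.

Since $K_i$ lies in no small $A_0$-light set, Menger's theorem gives four paths from $K_i$ through $D_i$, to the three vertices of $Y_i$ and to $A_0$. For $N$ of the indices the last path ends in the same vertex. This is a $3$-system, which is impossible. So we get a set $A_1\supseteq A_0$.

Finally, apply Lemma~\ref{lem:imp} with $C=\emptyset$ and $p=3$ to each single vertex of $A_1$. Let $A_2$ be the union of $A_1$ and the resulting sets, and let $B$ be the big component of $G-A_2$. We claim:
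\[ \text{every $K\in\mathcal K$ with $K\subseteq B$ lies in a small $A_1$-light set.}\tag{$*$} \]
If $K\in\mathcal K'$, this is the property of $A_1$. Otherwise $K$ lies in a small $A_0$-light set $D$. If $|N(D)\setminus A_0|\le2$, take the component of $D-A_1$ that contains $K$. If $|N(D)|\le3$, then $D$ avoids $A_1$, because otherwise $A_2$ would cut off $D$. This proves $(*)$.

\emph{Step 2: moving the boundary to terminals.} Let $s\in B$ be a Steiner vertex, and let $D$ be a maximal small $A_1$-light set containing $s$. We claim that every Steiner vertex $z\in N(D)\cap B$ has exactly one neighbour in $D$, and that this neighbour is not a Steiner vertex of $B$.

If $z$ has a neighbour $z'\in D$ that is a Steiner vertex of $B$, put $K=\{z,z'\}$. Otherwise put $K=\{z\}$. Let $D'\supseteq K$ be given by $(*)$. For the following count we identify $A_1$ to one vertex. The set $D\cup D'$ is connected, small and larger than $D$, so it has at least four neighbours. Let
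\[ L=(N(D)\cap D')\cup(N(D')\cap D)\cup(N(D)\cap N(D')). \]
Then $|L|+|N(D\cup D')|=|N(D)|+|N(D')|\le6$, so $|L|\le2$. We have $z\in L$. By maximality $D\not\subseteq D'$, and $D\cup\{z\}$ is connected, so there is a vertex $y\in N(D')\cap D$. Thus $L=\{z,y\}$.

It follows that $D\cap D'$ has no neighbours in $G$ other than $z$ and $y$, and that all neighbours of $z$ in $D$ lie in $(D\cap D')\cup\{y\}$. As the instance is reduced, $D\cap D'$ consists of subdividing vertices. These are terminals, so $z'$ does not exist. The underlying $3$-connected graph is simple, so at most one of its edges at $z$ leads to $y$. Hence $z$ has only one neighbour in $D$, and the claim follows.

Let $F_s$ be the set of edges with an end in $D$, without the edges at such vertices $z$. For an edge set $F$, let $\partial F$ be the set of vertices outside $A_1$ that have edges both in $F$ and not in $F$. Put $\mu(F)=|\partial F|+1$ if $F$ has an edge at $A_1$, and $\mu(F)=|\partial F|$ otherwise. Then $F_s$ contains all edges at $s$, we have $\mu(F_s)\le3$, and $\partial F_s$ contains no Steiner vertex of $B$.

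\emph{Step 3: uncrossing.} For all $F,F'$ we have $\mu(F\setminus F')+\mu(F'\setminus F)\le\mu(F)+\mu(F')$, as one checks vertex by vertex. Also $\partial(F\setminus F')\subseteq\partial F\cup\partial F'$. So if two of our sets intersect, we can remove the intersection from one of them and keep $\mu\le3$. We end with disjoint sets $F_1,\dots,F_m$ with the same union.

Let $I_j$ be the set of vertices outside $A_1$ all of whose edges lie in $F_j$. Every Steiner vertex of $B$ lies in some $I_j$. Let $A$ be the union of $A_2$ and of the sets $\partial F_j$ for which $I_j$ meets $A_2$, so $|A|\le4|A_2|$. Let $M=A\cup(B\setminus\bigcup I_j)$. Then $M\subseteq A\cup T$.

A component of $G-M$ outside $B$ is small and has all its neighbours in $A$. Any other component lies in a single $I_j$, and is therefore small. If $I_j$ meets $A_2$, all its neighbours are in $A$. Otherwise it is $A$-light because $\mu(F_j)\le3$.

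Apart from the uncrossing, in which the total size of the sets decreases, all steps are searches over vertex sets of bounded size.
\end{proof}

\section{Description of algorithm}
Section~\ref{s:menu} defines the subproblems. Sections~\ref{s:dp} and~\ref{s:pf} give two ways of combining solved subproblems. Section~\ref{s:pre} reduces the problem to reduced instances, and Section~\ref{s:alg} puts everything together.

\subsection{Menus}\label{s:menu}
For a vertex set $D$, let $E(D)$ be the set of edges with an end in $D$. A \emph{request} for $D$ is a non-empty family $\pi$ of disjoint non-empty subsets of $N(D)$. An \emph{answer} is a set $F\subseteq E(D)$ such that the edges of $F$, the sets of $\pi$ and the singletons of the terminals in $D$ form a connected hypergraph.

A \emph{menu} for $D$ contains a lightest answer to every request that has an answer. Each entry $F$ of a menu gives an \emph{option} of cost $w(F)$. Its \emph{blocks} are the intersections of the components of $F$ with $N(D)$.

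Let $I_1,\dots,I_m\subseteq D$ be disjoint, pairwise non-adjacent sets with menus. A \emph{selection} for a request $\pi$ of $D$ consists of one option for each $I_j$ and some edges of $E(D)\setminus\bigcup E(I_j)$. We require that these edges, the chosen blocks, the sets of $\pi$ and the singletons of the terminals in $D\setminus\bigcup I_j$ form a connected hypergraph.

\begin{observation}\label{obs:sel}
A cheapest selection yields a lightest answer to $\pi$.
\end{observation}
\begin{proof}
Every selection yields an answer of the same weight. Conversely, take an answer and treat the sets $I_j$ one at a time. The components of the current hypergraph outside $E(I_j)$ define a request on $N(I_j)$, and the edges used in $E(I_j)$ answer it. Replace these edges by the blocks of the corresponding menu entry. If the request is empty, then $I_j$ has no terminals and we take the empty entry.
\end{proof}

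\subsection{Dynamic programming when terminals avoid a grid}\label{s:dp}
A \emph{$c$-near embedding} of a graph deletes at most $c$ apex vertices and draws the rest on a surface of Euler genus at most $c$, except for at most $c$ vortices. A vortex is attached to a face and has a path decomposition of width at most $c$ along this face. We use two further results.
\begin{description}
\item[Excluding a rooted grid~\cite{PTW,GPW}.] For every $g$ there are a $c$ and a polynomial time algorithm for the following task. Given a graph with \emph{red} vertices, it finds either a model of the $g\times g$ grid with a red vertex in each branch set, or a tree decomposition of adhesion at most $c$ in which each node is of one of two kinds. Either it is a leaf with no red vertex outside the neighbouring bag, or its torso comes with a $c$-near embedding. In the latter case the apex set and the interiors of the vortices contain all red vertices of the bag, and also the adhesion set of every branch that has a red vertex outside the bag.
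\item[Local treewidth~\cite{Grohe}.] If a graph has a $c$-near embedding without apices, then the treewidth of each connected minor is bounded in terms of $c$ and the radius of the minor.
\end{description}

\begin{lemma}\label{lem:order}
Given such a decomposition of a graph with red set $R$, one can compute a path $P$ with vertex set $R$, made of new edges, such that the following holds. For every subgraph $H$ for which $H-R$ is a forest, the treewidth of $H\cup P$ is bounded in terms of $c$.
\end{lemma}
\begin{proof}
Root the decomposition at a node of the second kind. (If there is none, then $|R|\le c$.) A red vertex \emph{belongs} to the highest node that contains it. A child is \emph{red} if some red vertex belongs to a node of its subtree. The \emph{items} of a node $t$ are its red children and the red vertices that belong to it.

Apart from apices, a vertex item lies in a vortex bag. So does the adhesion set of a red child, since it is a clique of the torso. Assign each item to such a bag, using an extra vortex for the items that involve only apices. Sort the items by vortex and by position in the vortex. Replacing each child recursively by its own list defines $P$.

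The red vertices that belong to the subtree of $d$ form a subpath of $P$. Add its two ends to the bags of $d$ and of its parent. This gives a tree decomposition of $H\cup P$ of adhesion at most $c+2$. For $t$ the root or a red node, let $H_t$ be the part of $H\cup P$ on the bag of $t$ and on the subtrees of its non-red children. Add cliques on the adhesion sets of the parent and of the red children. As $H\cup P$ is a subgraph of a clique-sum of the graphs $H_t$, it suffices to bound their treewidth.

Delete from $H_t$ the apices, the adhesion set of the parent, and the ends of the at most $c$ edges of $P$ that pass from one vortex to the next. Call the result $H'_t$. Repeat vortex bags so that every item has its own bag. The added vertices, the added cliques and the edges of $P$ then fit into the vortices, at the price of three more vertices per bag. Let $U$ be the set of all vortex vertices. Then $H'_t-U$ is a subgraph of $H-R$, and so it is a forest.

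If $H'_t$ had large treewidth, it would have a large grid minor. Every cycle meets $U$, so after merging $2\times2$ blocks every branch set meets $U$. Replacing the subtrees of the non-red children by their adhesion cliques keeps such a model, which now lies in a graph with a near embedding without apices. Add to each vortex a vertex adjacent to all of it. We obtain a connected minor of radius $O(c)$ that contains a large grid. This contradicts the bound on local treewidth.
\end{proof}

\begin{lemma}\label{lem:dp}
Fix $g\geq2$ and $q$. Let $Y\subseteq D$ with $|N(D)|\le q$. Suppose that every component of $G[D]-Y$ has at most $q$ neighbours and comes with a menu. In deterministic polynomial time one can compute either a menu for $D$, or a terminal grid of order $g$ all of whose rows meet $Y$.
\end{lemma}
\begin{proof}
In $G[D]$, contract each component of $G[D]-Y$ that contains a terminal into a \emph{hub}. Colour the hubs and the terminals red, and apply the structure theorem. A red grid expands to a terminal grid in $G$. A branch set that misses $Y$ is a single hub, and hubs are not adjacent, so every row meets $Y$.

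Otherwise let $r_1,\dots,r_{m-1}$ be the red vertices in the order of Lemma~\ref{lem:order}. Fix a request $\pi$. We have $m$ \emph{demands}. A hub demands one of its options, a terminal $t$ demands the block $\{t\}$, and the last demand consists of the sets of $\pi$. Consider a cheapest selection, whose edges we may assume to form a forest. Let $H$ consist of its edges inside $D$ and of all edges at hubs. Then $H\cup P$ has bounded treewidth.

Form a hypergraph from the selected edges and one hyperedge for each demand $i$. This hyperedge contains the vertices of the chosen blocks and two auxiliary vertices $a_{i-1},a_i$. Take a tree decomposition of $H\cup P$, replace each hub by its neighbours, add $a_{i-1},a_i$ wherever $r_i$ occurred, and add $N(D)$, $a_{m-1}$ and $a_m$ everywhere. This shows that the hypergraph has a branch decomposition of constant width $c'$. On either side of any of its cuts, the demands form at most $c'+1$ intervals.

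A \emph{state} is a triple $(J,Z,\sigma)$. Here $J$ is a union of $O(c')$ intervals of demands, $Z$ is a set of $O(c')$ vertices, and $\sigma$ is a partition of $Z$. It describes a choice of options for $J$ and a multiset of edges in which every component meets $Z$ and every class of $\sigma$ is connected. States are derived by three rules.
\begin{itemize}
\item A single edge or a single option gives a state with its own cost.
\item Two states with disjoint sets $J$ can be united. We join the partitions and add the costs.
\item A vertex that is not alone in its class can be removed from $Z$.
\end{itemize}
There are polynomially many states, and their cheapest derivations can be found by iterating the rules.

A derivation of a state with all demands and a single class yields a selection of at most the same cost. Conversely, the cheapest selection is derived by following its branch decomposition, where we never remove one fixed vertex of $\pi$ from $Z$. Observation~\ref{obs:sel} completes the proof.
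\end{proof}

If $G$ has no terminal grid of order $g$, we can take $Y=D=V(G)\setminus\{t\}$ for a terminal $t$. Then Lemma~\ref{lem:dp} already solves \ST{}.

\subsection{Pfaffians when all pieces are light}\label{s:pf}
The next lemma extends the algebraic algorithm for spanning trees in $3$-uniform hypergraphs~\cite{CGM,PS} to a constant number of apices.

\begin{lemma}\label{lem:pf}
Let $N(D)\subseteq A\subseteq M\subseteq A\cup T$ with $|A|$ constant. Suppose that every component of $G[D]-M$ is $A$-light and comes with a menu. Then a menu for $D$ can be computed, with high probability, in time polynomial in $n$ and $W$.
\end{lemma}
\begin{proof}
Fix a request. The \emph{pieces} are the components of $G[D]-M$, the remaining edges of $E(D)$ (each with the options of taking it or not), and the request (with one option). Guess which vertices of $A$ a cheapest selection uses. Let $V'$ consist of these and of $(M\cap D)\setminus A$, and discard the options that leave $V'$.

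We must choose one option per piece so as to connect $V'$. Allow the blocks of an option to be split at no change in cost. Draw each block as a star on its vertices. We may then require that the chosen stars form a spanning tree of $V'$.

Let $\mathbb F$ be a large field of characteristic two. We work in the commutative algebra over $\mathbb F(\tau)$ with generators $\xi_v$ for $v\in V'$ and relations $\xi_v^2=0$. We set $\xi_v=0$ for one vertex $v$ of the request. For an option $o$, let $\omega_o$ be the product of $\xi_u+\xi_v$ over the edges $uv$ of its stars. For a piece $P$ put
\[ g_P=\sum_{o} z_o\,\tau^{\mathrm{cost}(o)}\,\omega_o, \]
where the sum is over the options of $P$ and the $z_o\in\mathbb F$ are random. A product of forms $\xi_u+\xi_v$ contains the monomial in all the generators exactly if the edges $uv$ form a spanning tree, and then with coefficient one. So the coefficient of this monomial in $\prod_Pg_P$ enumerates the valid choices. By the Schwartz--Zippel lemma, its lowest power of $\tau$ is the optimum with high probability.

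Write $g_P=g'_P+g''_P$, where $g'_P$ arises by setting $\xi_v=0$ for all $v\in A$. Every monomial of $g''_P$ contains a variable of $A$, so a product of more than $|A|$ of the $g''_P$ vanishes. Each $g''_P$ has constantly many monomials. It thus suffices to compute polynomially many single coefficients of products of the $g'_P$.

As $P$ is light, $g'_P$ lies in the subalgebra generated by two linear forms. These are $\xi_u,\xi_v$ if $u,v$ are its only neighbours outside $A$. They are $\xi_u+\xi_{u'},\xi_v+\xi_{u'}$ if its neighbours are $u,v,u'$. The constant term of $g'_P$ comes from the fully split options, and is non-zero with high probability. So up to a scalar $g'_P=(1+\ell)(1+\ell'\ell'')$ for linear forms $\ell,\ell',\ell''$.

All linear forms have square zero, and therefore
\[ (1+\ell)(1+\ell')=(1+\ell+\ell')(1+\ell\ell'),\qquad 1+(\ell+\ell')\ell''=(1+\ell\ell'')(1+\ell'\ell''). \]
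These identities turn any product of the $g'_P$ into a scalar multiple of $(1+\ell)\prod_{u<v}(1+m_{uv}\xi_u\xi_v)$. Each coefficient of the last product is a sum over perfect matchings. In characteristic two it is a principal Pfaffian of $(m_{uv})$, which can be computed in polynomial time. Finally, an optimal selection is recovered by deleting options one at a time.
\end{proof}

\subsection{Preprocessing}\label{s:pre}
\begin{lemma}\label{lem:pre}
For every $k$ there is a $k'$ such that \ST{} on $k$-free instances reduces in polynomial time to computing menus of connected sets with two neighbours in reduced $k'$-free instances. The total weight grows by at most a factor of three.
\end{lemma}
\begin{proof}
Following~\cite{GNK}, we allow \emph{virtual edges}. For us, a virtual edge $uv$ is a weighted path $u,t,t',v$ whose middle edge is heaviest, where $t,t'$ are terminals of degree two called \emph{twins}. The \emph{skeleton} is the multigraph in which each such path counts as one edge. We maintain that contracting all twin pairs gives a $k$-free instance.

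This invariant implies that the instance itself is $k'$-free. By Observation~\ref{obs:type}, for large $k'$ each $O^{p,r}_{k'}$ has a model of $O^{p,r}_k$ with at least two terminals in every terminal branch set. Suppose our instance had such a model. A twin pair meets at most two branch sets, so by Hall's theorem we can assign to each terminal branch set its own ordinary terminal or twin pair. Move every split pair into one of its two branch sets, respecting the assignment. As twins have degree two, this keeps a model, which survives the contraction of the pairs. This is a contradiction.

We apply the first applicable rule until the skeleton has at most two edges or there is at most one terminal.
\begin{enumerate}
\item Discard components without terminals, and split the instance at a cut vertex $v$ of the skeleton. If both sides have terminals other than $v$, then $v$ becomes a terminal in both. Otherwise keep only a side that contains all terminals. The new instances are minors of the old one.
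\item If a cycle consists of terminals, delete its heaviest edge. Some optimal tree avoids this edge. If it was part of a virtual edge, contract the other two edges of that path, which are now forced.
\item Fix a skeleton edge $e_0$ that is virtual or incident with a terminal. Take a minimal set $F\not\ni e_0$ of at least two skeleton edges that shares exactly two vertices $u,v$ with the other edges. Replace $F$ by a single edge, as follows.
\end{enumerate}
If $F$ has no inner terminal, we use an ordinary edge whose weight is the distance from $u$ to $v$ in $F$. Otherwise let $f_u$, $f_v$, $d$ and $c$ be the least weights of subgraphs of $F$ that connect each inner terminal, respectively, to $u$, to $v$, to one of $u$ and $v$, and to both. Then $d\le f_u,f_v\le c$. Some terminal is not inner, so the optimum depends on $F$ only through these four numbers. A virtual edge with weights $c-f_v$, $c-d$, $c-f_u$ has the same four numbers up to a common additive constant. We use this edge.

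The skeleton is $2$-connected, so a component of $F-\{u,v\}$ with a terminal is adjacent to both $u$ and $v$. Contracting it shows that the invariant is kept. The value $c-d$ is at most the sum of the ordinary weights and middle weights in $F$. Hence the sum of all ordinary and middle weights never increases.

To compute the four numbers, replace the \emph{rest} of the skeleton by one edge $uv$, which is virtual if the rest has an inner terminal. This keeps the invariant for the same reason. By the minimality of $F$, the resulting skeleton is a triangle, three parallel edges, or simple and $3$-connected. The first two cases have constant size. In the third case the instance is reduced with $v_0=u$, because rule 2 does not apply. The four numbers can then be read from a menu for the interior of $F$.
\end{proof}

\subsection{Our algorithm}\label{s:alg}
\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
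By Lemma~\ref{lem:pre} we may assume that the instance is reduced and $k$-free. Let $a$ be as in Lemma~\ref{lem:struct}, and put
\[ \kappa=a+3,\qquad h=(\kappa+1)^5,\qquad q=4\kappa+2. \]
Let $g>h+\kappa+1$ be large enough for Lemma~\ref{lem:struct}. Compute an unbreakable decomposition for $\kappa$. A \emph{flap} is a connected set with at least one and at most $q$ neighbours. We compute menus for all flaps, in order of increasing size.

Let $D$ be a flap and $S=N(D)$. Choose a bag $X$ such that every component of $G-X$ contains at most $q/2$ vertices of $S$. Let $Y$ consist of $X\cap D$ and one arbitrary vertex of $D$. Every component of $G[D]-Y$ is smaller than $D$ and has at most $\kappa+q/2+1\le q$ neighbours, so its menu is known. Apply Lemma~\ref{lem:dp}. If it returns a menu, we are done with $D$.

Otherwise we have a terminal grid, all but at most one of whose rows meet $X$. Let $A$ and $M$ be given by Lemma~\ref{lem:struct}. Consider a component $I$ of $G[D]-M$, and let $I^+$ be the component of $G-M$ that contains it. The set $I^+$ is small and has at most $\kappa$ neighbours. So more than $h$ rows meet $X$ and avoid $N[I^+]$. By unbreakability $|X\cap I^+|\le h$, and hence $|Y\cap I|<g$.

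A component of $G[I]-Y$ lies in a component of $G[D]-Y$ and has at most $\kappa$ further neighbours. It thus has at most $2\kappa+q/2+1=q$ neighbours, and its menu is known. Apply Lemma~\ref{lem:dp} to $I$ and $Y\cap I$, with $q+\kappa$ in place of $q$. It cannot return a grid because $|Y\cap I|<g$, so it returns a menu for $I$.

Now add to $A$ the neighbours of the at most $q$ components of $G-M$ that meet $S$, and then add $S$ to both $A$ and $M$. The size of $A$ is still constant, and every component of $G[D]-M$ is $A$-light. Lemma~\ref{lem:pf} gives a menu for $D$.

\emph{Runtime analysis.} There are $O(n^{q+1})$ flaps, and each takes time polynomial in $n$ and $W$. We choose the field large enough that all the polynomially many random tests succeed with high probability.
\end{proof}

\section{Hardness}
We prove Theorem~\ref{thm:main}(2) by three reductions. All numbers are written in unary.

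An instance of \textsc{Boundary Flow} is a graph drawn in a disc, an integer $U$, an integer $\rho_e\ge0$ for each edge, and a function $h_v\colon\{-U,\dots,U\}\to\mathbb Z$ for each vertex on the boundary. We ask for an integer flow $f$, with values in $[-U,U]$ and conservation at the inner vertices, such that
\[ \sum_e\rho_ef_e^2+\sum_vh_v(z_v)\le0. \]
Here $z_v\in[-U,U]$ is the net outflow of $v$.

\begin{lemma}\label{lem:flow}
\textsc{Multicoloured Clique} with $N$ vertices and $\ell$ colours reduces to \textsc{Boundary Flow} in time $f(\ell)N^{O(1)}$.
\end{lemma}
\begin{proof}
Label vertex $v\in\{1,\dots,N\}$ by $v^2+3N^2v$, so that the sum of two labels determines the pair. Let $x_i$ range over the labels of colour $i$, and let $x_{ij}$ range over the label sums of the edges between colours $i$ and $j$. There is a multicoloured clique exactly if $\sum_{i<j}(x_i+x_j-x_{ij})^2$ can be zero. Renaming, we have variables $x_1,\dots,x_\nu$, with $x_i$ in a list $L_i$, and a form $x^{\mathsf T}Qx\ge0$. The symmetric integer matrix $Q$ depends only on $\ell$.

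\emph{The network.} Put $m=2\nu$. Take a square grid with $\nu(m+1)$ columns and $\rho_e=1$. Its top vertices are \emph{inputs}, divided into $\nu$ consecutive groups of $m+1$. Suppose we inject amounts with sum zero at the inputs, and let $\phi$ be the vector of their prefix sums, with one entry for each top edge.

Flows in a plane graph are differences of face potentials. So the least cost of a real flow is $\phi^{\mathsf T}\Lambda\phi$, where $\Lambda$ is the response matrix of the dual network. This network has one boundary node above each top edge, and one of potential zero for the rest of the outer face. Let $J_i$ be the set of the $m$ nodes inside group $i$. For $i\ne j$, the sets $J_i$ and $J_j$ are joined by $m$ disjoint nested paths through inner nodes. By the theorem of Curtis, Ingerman and Morrow on circular minors~\cite[Theorem~4.2]{CIM}, the block $\Lambda_{ij}$ with rows $J_i$ and columns $J_j$ is invertible.

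We choose rational vectors $a_i$ supported on $J_i$ such that $a_i^{\mathsf T}\Lambda a_j=Q_{ij}$ for all $i\ne j$. We do so in order, and maintain for each later $i$ that the vectors $\Lambda_{ij}a_j$ chosen so far are linearly independent. By this invariant, the equations for the next vector define an affine space of dimension more than $m-\nu=\nu$. The invariant forbids finitely many subspaces of dimension less than $\nu$, so a choice exists.

Multiply all $a_i$ by a positive integer $\lambda$ that makes them and their optimal flows integral. For $\phi=\sum x_ia_i$ the optimal flow is then integral, by linearity. Its cost is
\[ \lambda^2x^{\mathsf T}Qx+\sum_i\gamma_ix_i^2 \]
for certain integers $\gamma_i$. This $\phi$ corresponds to injecting $b_{it}x_i$ at input $t$ of group $i$, for certain integers $b_{it}$. All of these constants depend only on $\ell$.

\emph{Forcing the inputs.} Above group $i$, place a path $u_1,\dots,u_{2m+2}$ with its vertices on the boundary. Join $u_{2t-1}$ and $u_{2t}$ to input $t$. For each edge $e$ at a vertex $u$ of this path, choose an integer $c_{ue}$, positive for the odd vertices and negative for the even ones. We take $\pm1$ on the edges of the path, and make the two numbers at input $t$ sum to $b_{it}$. Let $c_u=\sum_ec_{ue}$.

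Using large values of $h_u$, we allow only the net outflows $c_ux_u$ with $x_u\in L_i$. If $f_{ue}$ denotes the flow out of $u$ along $e$, then
\[ \sum_e\frac{(f_{ue}-c_{ue}x_u)^2}{|c_{ue}|}=\sum_e\frac{f_{ue}^2}{|c_{ue}|}-|c_u|x_u^2. \]
So a large integer multiple of the left-hand side can be charged as a penalty, using the coefficients $\rho_e$ and the function $h_u$. All penalties vanish exactly if $f_{ue}=c_{ue}x_u$ throughout. In that case the edges of the path force all $x_u$ to equal one value $x_i\in L_i$, and input $t$ receives $b_{it}x_i$.

Finally, subtract $\gamma_ix_{u_1}^2$ in $h_{u_1}$. Let a non-zero penalty exceed the sum of all these corrections in absolute value, and let $U$ exceed all intended flows. Then the least cost is at most zero exactly if $x^{\mathsf T}Qx=0$ for some choice from the lists. All numbers are at most $f(\ell)N^{O(1)}$.
\end{proof}

In \textsc{Boundary Exact Cover} we are given weighted sets of size at most three. Their incidence graph is drawn in a disc, and touches the boundary exactly at the sets of size three. We ask for a partition of the elements into sets of total weight at most $\beta$. Adding a constant per element makes the weights non-negative.

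\begin{lemma}\label{lem:cover}
\textsc{Boundary Flow} reduces to \textsc{Boundary Exact Cover} in polynomial time.
\end{lemma}
\begin{proof}
Replace each edge $e$ by $U$ unit arcs in each direction, the $j$th of cost $\rho_e(2j-1)$. Attach to each boundary vertex $U$ unit sinks and $2U$ unit sources.

Replace each original vertex, with $d$ incident arcs, by $d$ concentric clockwise cycles crossed by $d$ radial paths that continue these arcs. Any set of arcs with equally many entering and leaving can be joined by vertex-disjoint paths inside this gadget. Indeed, join an entering arc to a leaving arc that follows it next clockwise along the outermost cycle, and repeat on the next cycle. Thus flows correspond to systems of vertex-disjoint paths and cycles.

Give each vertex $v$ elements $v^-,v^+$ and the set $\{v^-,v^+\}$, except that a source has only $v^+$ and a sink only $v^-$. An arc $uv$ becomes the set $\{u^+,v^-\}$, with the cost of the arc. At every vertex the entering arcs are consecutive, so the drawing stays planar. Exact covers correspond to path systems that use all sources and sinks.

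It remains to switch sources off. For the sources $s_1,\dots,s_{2U}$ of a boundary vertex $v$, add elements $a_i,b_i$ and the sets
\[ \{a_i,s_i^+,b_i\},\qquad\{b_i,a_{i+1}\},\qquad\{a_i\},\qquad\{b_{2U}\}. \]
These form a chain with the triples on the boundary. If triple $i+1$ is chosen, then only triple $i$ can cover $b_i$. So the chosen triples are the first $j$ for some $j$, and every $j$ is possible. The net outflow of $v$ is then $U-j$. Give triple $i$ the weight $h_v(U-i)-h_v(U-i+1)$. The weight of a cheapest cover is now the least cost of a flow minus $\sum_vh_v(U)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
The class contains all instances of one of the types $(2,3)$, $(3,3)$, $(3,4)$. We reduce from \textsc{Boundary Exact Cover}. Elements become terminals. Each set becomes a Steiner vertex, adjacent to its elements and to one more terminal, its \emph{parent}. Sets of size three are stars, and the other sets are claws. For type $(2,3)$, every parent is $x$.

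For $p=3$ we need parents in the disc. Take a spanning tree of the faces of the drawing, where faces are adjacent across incidence edges. Root it at a face that touches the boundary, and put a new terminal $g_0$ into that face. Every face will have a \emph{ground}, and $g_0$ is the ground of the root face.

Suppose the tree crosses the incidence between a set $e$ and an element $u$, from a face with ground $g'$ into a child face. Replace $u$ in $e$ by a new element $u'$. Add a new element $g$ and two \emph{crossing sets} $\{u',g\}$ and $\{g,u\}$ of weight zero, drawn along the old incidence. This is an equivalent exact cover instance. The element $g$ is the ground of the child face, and both crossing sets have parent $g'$.

Every other set takes the ground of an incident face as its parent, except that for $r=3$ the stars take $x$. For $r=3$ we also treat $g_0$ as an element, with a single crossing set $\{g_0\}$ of weight zero, which is a star with parent $x$. The instance has type $(3,r)$.

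Let there be $n_0$ elements that are not grounds and $n_1$ elements that are. An edge from a set to one of its elements has weight $M_0$ or $M_1$, respectively. The edge from a set $e$ to its parent has weight $w_e+|e|M_2$. The budget is
\[ n_0M_0+n_1M_1+(n_0+n_1)M_2+\beta, \]
where each $M_i$ exceeds the sum of the terms to its right. An exact cover of weight at most $\beta$ gives a Steiner tree within this budget.

Conversely, take a tree within the budget. Every element that is not a ground is a leaf. The only Steiner vertices adjacent to two of the other terminals are the crossing sets. So each ground element $g$ is reached through one of its crossing sets, using both the edge to $g$ and the edge to the parent. The budget allows no further edges of weight $M_1$.

Hence every set that is joined to one of its elements is also joined to its parent. These sets cover all elements. By the budget their sizes sum to at most $n_0+n_1$, so they form an exact cover, of weight at most $\beta$. Lemmas~\ref{lem:flow} and~\ref{lem:cover} complete the proof.
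\end{proof}

\end{document}
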